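# Hadamard matrices of order 2ᵗv with t bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $t_0$ such that every positive multiple of $2^{t_0}$ is the order of a Hadamard matrix. This solves the bounded exponent problem. In particular, the Hadamard orders have positive lower density and bounded gaps, and Hadamard's determinant bound is attained up to a constant factor in every order.

## 1. Introduction

A *Hadamard matrix* of order $n$ is a $\pm1$ matrix $H$ with $HH^T=nI$. If one exists, we call $n$ a *Hadamard order*. For odd $v$, let $t(v)$ be the least $t$ such that $2^tv$ is a Hadamard order. The Hadamard conjecture says that $t(v)\le 2$.

### Previous results

Seberry [16] proved $t(v)\le 2\log_2v+O(1)$. The coefficient was lowered by Craigen [3], by Craigen, Holzmann and Kharaghani [4], and by Livinskyi [12]. Du and Jiang [8] obtained $t(v)\le 6\lfloor\frac1{40}\log_2 v\rfloor+10$.

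The strongest bound I know of is Kolpakov's claim that
$$t(v)\le 2^{O(3^{\log^*v})},$$
even for symmetric matrices, where $\log^*$ is the iterated logarithm. I know this claim only as reported in [17], and I do not use it.

De Launey [5] showed that, for each $\epsilon>0$, one has $t(v)\le 2+\epsilon\log_2v$ on a set of positive density. De Launey and Gordon [6] showed that there are at least
$$\frac{x}{\log x}\exp\big((0.8178\ldots+o(1))(\log\log\log x)^2\big)$$
Hadamard orders up to $x$, and pointed out that positive density was unknown.

All these bounds for $t(v)$ tend to infinity. Whether $t(v)$ is bounded is Problem 13 in the October 2026 survey of Egan, Kotsireas, London and Ó Catháin [9]. They also ask whether the Hadamard orders contain an infinite arithmetic progression.

### New results

**Theorem.** *There is an absolute constant $t_0$ such that a Hadamard matrix of order $2^tv$ exists for all integers $v\ge1$ and $t\ge t_0$.*

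**Corollary.**

1. *The Hadamard orders contain an infinite arithmetic progression. Hence they have positive lower density and bounded gaps.*
2. *There is an absolute constant $c>0$ such that, for every $n$, some $n\times n$ matrix with entries $\pm1$ has determinant at least $c\,n^{n/2}$.*

Part 1 is immediate. Part 2 follows from part 1 and a theorem of Brent, Osborn and Smith [1]: the maximal determinant is at least $\kappa_dn^{n/2}$, where $\kappa_d>0$ depends only on the difference $d$ between $n$ and the largest Hadamard order not exceeding $n$.

The constant $t_0$ given by the proof is very large, and I have not computed it. The case $t_0=2$ remains open.

### Method

Harada and Miezaki [10], following Chapman [2], construct orthogonal frames of every admissible norm in certain lattices in three steps:

- Norms of frames can be multiplied.
- Norms can be added, using a $2\times2$ array of commuting matrices built from a skew weighing matrix.
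- A representation theorem from number theory shows that these operations reach the required norms.

A Hadamard matrix is a frame of $\mathbb Z^n$ with coordinates $\pm1$. We carry out the same three steps over Laurent polynomials, with the same array, and keep track of supports (§§2–4).

This gives weighing matrices of one common weight, with two kinds of support. One kind comes from a complete bipartite graph that is slightly too large, with thin bands removed. The other comes from complete bipartite graphs that are slightly too small, with thin bands added. Each kind forces a large divisor on its order, but the two divisors have bounded gcd. In §§5–6 we fit 24 such supports together exactly, and the large divisors disappear from the final order.

The symmetric placement of Golay pairs in Lemma 1 follows Craigen [3]. Multiplying polynomial matrices with delays is standard in the theory of complementary sequences. The idea of combining an order just above the target with one just below it is inspired by Miyamoto [13].

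### Results used

**(A)** (Paley [15].) If $p\equiv3\pmod 4$ is prime, there is a matrix $C$ of order $p+1$ with zero diagonal, entries $\pm1$ elsewhere, $C^T=-C$ and $CC^T=pI$. Thus $I+C$ is a Hadamard matrix.

**(B)** (See Muzychuk and Xiang [14].) For every odd $m$, the number $4m^4$ is a Hadamard order.

**(C)** (Drappeau and Shao [7].) There are constants $s_0$ and $C_0$ such that every sufficiently large integer $\nu$ is a sum of $s_0$ fourth powers of positive integers whose prime factors are all at most $(\log\nu)^{C_0}$.

**(D)** There is $\eta>0$ such that, for large $x$, there are $\gg x/\log^2x$ primes $p\in(x/2,x]$ for which $p\equiv3\pmod 8$ and $p+1$ has no odd prime factor up to $x^\eta$. This is a standard consequence of the fundamental lemma of the sieve and the Bombieri–Vinogradov theorem [11, Chapters 6 and 17].

We also use the fact that $2$ is a Hadamard order and that products of Hadamard orders are Hadamard orders.

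## 2. Frames and patterns

We write $J_d$ for the all-ones matrix of order $d$, and $H_d$ for a Hadamard matrix of order $d$.

Let $\Lambda=\mathbb Z[z^{1/2},z^{-1/2}]$. For a matrix $A$ over $\Lambda$, let $A^*$ be its transpose with $z$ replaced by $z^{-1}$. Let $|A|$ be obtained by replacing every coefficient of every entry by its absolute value.

A square matrix $A$ is a *frame* of *norm* $\lambda$ if $AA^*=\lambda I$ with $\lambda$ a positive integer. A *weighing matrix* is a frame with entries $0,\pm1$. Put
$$\Phi(A,B)=\begin{pmatrix}A&B\\-B^*&A^*\end{pmatrix}.$$
Suppose that $AB=BA$, $AA^*=\alpha I$ and $BB^*=\beta I$, with nonzero $\alpha,\beta\in\Lambda$. Then also $A^*A=\alpha I$ and $B^*B=\beta I$, and
$$\Phi(A,B)\,\Phi(A,B)^*=(\alpha+\beta)I.\tag{1}$$
The array in [10] is $\Phi(aI+bW,\,cI+dW)$ for a skew weighing matrix $W$.

For integers $0\le\alpha<\beta$, define the *band*
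$$S(\alpha,\beta)=\sum_{j=\alpha}^{\beta-1}\big(z^{j+1/2}+z^{-j-1/2}\big).$$
We call $\beta-\alpha$ its *length*. Note that $S(\alpha,\beta)+S(\beta,\gamma)=S(\alpha,\gamma)$.

### Multiplying norms

Let $R(d)$ be the set of integers $L\ge1$ for which there is a frame $A$ of order $d$ such that every row of $|A|$ sums to $1+z+\dots+z^{L-1}$. Such a frame has norm $L$.

**Lemma 1.**

(a) *$R(d)$ contains $1$ and is closed under multiplication.*

(b) *$R(d)\cap R(d')\subseteq R(d+d')$.*

(c) *If $d$ is a Hadamard order, then $d\in R(d)$. Hence $2\in R(d)$ for every even $d$.*

(d) *If $w\ge1$ has at most $k$ nonzero binary digits, then $8w\in R(2^{4k-1})$.*

*Proof.* (a) The identity matrix gives $1$. If $A$ and $B$ give $L$ and $L'$, then $A(z)B(z^L)$ gives $LL'$.

(b) Take the direct sum.

(c) Take $H_d\operatorname{diag}(1,z,\dots,z^{d-1})$. The second statement then follows from (b).

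(d) By (b), we may assume that $w$ is a sum of exactly $k$ powers of two. Split $S(0,w)$ into $k$ bands $S(\alpha,\alpha+2^j)$.

For each band take a Golay pair of length $2^j$, that is, polynomials $P,Q$ with $2^j$ consecutive coefficients $\pm1$ and with $PP^*+QQ^*$ constant. (These arise from $(1,1)$ by the steps $(P,Q)\mapsto(P+z^{2^i}Q,\,P-z^{2^i}Q)$.) Multiply $P$ and $Q$ by $z^{\alpha+1/2}$. Each of the four elements $f=P\pm P^*,\ Q\pm Q^*$ then has $|f|=S(\alpha,\alpha+2^j)$, and the four products $ff^*$ have constant sum.

List the $k$ quadruples consecutively as $f_1,\dots,f_{4k}$. Put $M_1=(f_1)$ and $M_{i+1}=\Phi(M_i,f_{i+1}I)$. By (1), $M=M_{4k}$ is a frame.

Index its rows and columns by $\mathbb F_2^{4k-1}$, with basis $e_2,\dots,e_{4k}$, and put $e_1=0$. Row $x$ has the entry $\pm f_i$ or $\pm f_i^*$ in column $x+e_i$, and zeros elsewhere. Choose a linear map $\chi$ to $\mathbb F_2^2$ that takes all four values on each of the $k$ quadruples of vectors $e_i$. Number these values $0,1,2,3$.

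In every row of the frame $M(z^4)\operatorname{diag}(z^{\chi(y)})$, each exponent $4j+c$ occurs exactly once, where $j\in\mathbb Z+\frac12$, $|j|<w$ and $0\le c\le3$. These exponents are $8w$ consecutive integers. Multiplying by a power of $z$ finishes the proof. ∎

### Adding norms

A *pattern* is a square matrix $G$ over $\Lambda$ all of whose coefficients are $0$ or $1$. It is *symmetric* if $G^*=G$. Patterns are *disjoint* if their sum is a pattern. Bands are symmetric patterns of order one.

By an *algebra* we mean a unital $\Lambda$-algebra of square matrices over $\Lambda$ that is closed under $*$. A pattern $G$ is *$d$-signable in* an algebra $\mathcal A$ if some frame is a $d\times d$ array of blocks $B_{ij}\in\mathcal A$ with $|B_{ij}|=G$ for all $i,j$. If no algebra is named, the full matrix algebra is meant.

Three facts follow directly from the definition.

- **(S1)** If $G$ is $d$-signable in $\mathcal A$ and $d'$ is a Hadamard order, then $G$ is $dd'$-signable in $\mathcal A$. (Tensor with $H_{d'}$.)
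- **(S2)** If $G$ is $dd'$-signable in $\mathcal A$, then $J_{d'}\otimes G$ is $d$-signable in $\operatorname{Mat}_{d'}(\mathcal A)$. (Regroup the blocks.)
- **(S3)** If a band $S$ is $d$-signable and $T\in\mathcal A$ is a weighing matrix, then $|T|S$ is $d$-signable in $\mathcal A$. (Replace each entry $f$ by $fT$.)

**Lemma 2.** *If $d$ is a Hadamard order and $L\in R(d)$, then every band of length $L$ is $2d$-signable.*

*Proof.* Let $A$ be a frame giving $L\in R(d)$. Every entry $f$ of $AH_d$ has $|f|=1+\dots+z^{L-1}$. Hence every entry $f$ of the frame
$$(AH_d)\otimes\big(H_2\operatorname{diag}(z^{\alpha+1/2},z^{-\alpha-L+1/2})H_2\big)$$
has $|f|=S(\alpha,\alpha+L)$. ∎

**Lemma 3.** *Let $d$ be a Hadamard order, and let $G_1,\dots,G_k$ be disjoint symmetric patterns. Suppose that $G_i$ is $d$-signable in $\mathcal A_i$, and that $\mathcal A_i$ commutes elementwise with $\mathcal A_j$ for $i\ne j$. Then $\sum G_i$ is $2^{k-1}d^{k+1}$-signable in the algebra generated by the $\mathcal A_i$.*

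*Proof.* Consider block matrices indexed by $(\mathbb Z/d)^k$. Let $W_i$ act as the frame for $G_i$ in the $i$th coordinate, and as the identity in the other coordinates. The $W_i$ commute, because their blocks do.

Put $M_1=W_1$ and $M_{i+1}=\Phi(M_i,I\otimes W_{i+1})$. By (1), $M=M_k$ is a frame. It has $u=2^{k-1}d^k$ block rows, indexed by $(\xi,x)\in\mathbb F_2^{k-1}\times(\mathbb Z/d)^k$.

Let $e_1=0$ and let $e_2,\dots,e_k$ be the basis of $\mathbb F_2^{k-1}$. For each $i$, row $(\xi,x)$ has a block with pattern $G_i$ in each column $(\xi+e_i,x')$ such that $x'$ agrees with $x$ outside coordinate $i$. This uses $G_i^*=G_i$. All other blocks are zero.

Give column $(\xi,x)$ the colour $\chi(\xi,x)=x_1+\dots+x_k\in\mathbb Z/d$. For each $i$, every block row then has exactly one of its $G_i$-blocks in each colour.

Take $H=H_u$. Define a block matrix $Y$ with $ud$ block rows by
$$Y_{(r,s),(r',s')}=\sum_{y:\ \chi(y)=s'-s}M_{ry}H_{yr'}\qquad(s,s'\in\mathbb Z/d).$$
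It is the product of $M\otimes I_d$, the block permutation $(y,s)\mapsto(y,s+\chi(y))$, and $H\otimes I_d$ (with scalar blocks). So $Y$ is a frame. Each block of $Y$ is a signed sum of $k$ blocks with patterns $G_1,\dots,G_k$, and therefore has pattern $\sum G_i$. ∎

We say *boundedly signable* for "$2^c$-signable with $c$ at most an absolute constant". Lemma 3, with (S1) and (S2), gives two rules.

- **(R1)** A sum of $O(1)$ disjoint symmetric patterns that are boundedly signable in mutually commuting algebras is boundedly signable in the algebra these generate.
- **(R2)** Let $a$ be a Hadamard order, let $k=O(1)$, and put $g=a^{k+1}$. Let $G$ be a sum of at most $k$ disjoint symmetric patterns, each $2^{O(1)}a$-signable in one commutative algebra $\mathcal C$. Then $J_g\otimes G$ is boundedly signable in $\operatorname{Mat}_g(\mathcal C)$.

## 3. Long lengths

Put $D=2^{15^3}$.

**Proposition 4.** *There is an absolute constant $K$ such that the following holds for all large integers $\ell$. If $4\mid d$ and $d\ge2^{21\ell}$, then every positive multiple $w<2^{\ell^3}$ of $D$ is a sum of at most $K$ elements of $R(d)$.*

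*Proof.* We first show that
$$32m^4\in R(d)\qquad(1\le m\le2^\ell).\tag{2}$$
Since $2\in R(d)$, we may assume that $m$ is odd. Put $u=4m^4$.

By (B) and Lemma 1(a),(c), we have $8u\in R(u)$. By Lemma 1(b),(d), we also have $8u\in R(2^{16\ell})$. Now $\gcd(u,2^{16\ell})=4$ and $d\ge u\,2^{16\ell}$, so $d$ is a nonnegative integer combination of $u$ and $2^{16\ell}$. Lemma 1(b) gives (2).

Put $b_j=15^j\ell^{3-j}$ for $0\le j\le3$. These numbers decrease when $\ell>15$. Splitting the binary expansion of $w$ gives
$$w=\sum_{j=0}^2 2^{b_{j+1}}\nu_j,\qquad 0\le\nu_j<2^{b_j}.$$
By (C), each $\nu_j$ is a sum of $O(1)$ fourth powers $y^4$, where $y<2^{b_j}$ has no prime factor above $2^\ell$. (Bounded values of $\nu_j$ are sums of ones.)

Write such a $y$ as a product of as few integers not exceeding $2^\ell$ as possible, say $r$ of them. Any two of these factors have product greater than $2^\ell$. Hence $r\le2b_j/\ell+1\le3b_j/\ell$, and so $5r\le b_{j+1}$.

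By (2) and Lemma 1(a), $2^{5r}y^4\in R(d)$. Therefore $2^{b_{j+1}}y^4\in R(d)$, and $w$ is a sum of $O(1)$ such numbers. ∎

## 4. Short lengths in every residue class

**Proposition 5.** *For all large $\ell$ there are primes $p,q\in(2^{22\ell-1},2^{22\ell}]$, with $p\equiv3\pmod8$ and $q\nmid p+1$, that have the following property. For each $e\ge1$, every residue class modulo $((p+1)q)^e$ contains a positive integer that is at most $2^{O_e(\ell^2)}$ and is a sum of $O_e(1)$ elements of $R(128)$.*

*Proof.* Put $x=2^{22\ell}$ and
$$\mathcal P=\Big\{\prod_{j\in T}8(1+2^j):\ T\subseteq\{1,\dots,22\ell\}\Big\}.$$
By Lemma 1(a),(d), every product of elements of $\mathcal P$ lies in $R(128)$. The elements of $\mathcal P$ are at most $2^{O(\ell^2)}$.

Distinct sets $T$ give distinct odd parts. To see this, cancel the common factors and reduce modulo $2^{j+1}$, where $j$ is the least remaining index. Hence $|\mathcal P|=x$.

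Let $\mathcal S_j$ be the set of sums of at most $j$ terms, each a product of at most $j$ elements of $\mathcal P$.

*Step 1: choice of the primes.* Call a prime $r$ *good* if $\mathcal P$ meets at least $r^{3/4}$ classes modulo $r$, and *bad* otherwise.

Let $Y\le x$, and let $r\le Y$ be bad. By Cauchy–Schwarz, the number of ordered pairs of distinct elements of $\mathcal P$ that are congruent modulo $r$ is at least
$$x^2Y^{-3/4}-x\ \ge\ \tfrac12x^2Y^{-3/4}.$$
Each nonzero difference has $O(\ell^2)$ prime factors. So there are $O(\ell^2Y^{3/4})$ bad primes up to $Y$.

Summing over dyadic ranges, the number of integers up to $x+1$ with a bad prime factor in $(x^\eta,x]$ is
$$O(\ell^2x^{1-\eta/4})=o(x/\log^2x).$$
By (D), we can therefore choose a prime $p\in(x/2,x]$ with $p\equiv3\pmod8$ such that every odd prime factor of $p+1$ is good and exceeds $x^\eta$. Then $p+1$ has at most $2+1/\eta$ prime factors, counted with multiplicity.

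Choose also a good prime $q\in(x/2,x]$. It exceeds $(p+1)/4$, so it does not divide $p+1$.

*Step 2: if $r$ is good or $r=2$, then $\mathcal S_4$ meets every class modulo $r$.* This is clear for $r=2$. Otherwise let $A$ be the image of $\mathcal P$ in $\mathbb Z/r$. For $t\not\equiv0\pmod r$, Cauchy–Schwarz and Parseval give
$$\Big|\sum_{u,v\in A}\exp(2\pi i\,tuv/r)\Big|\le\sqrt r\,|A|.$$
Hence the number of representations of any class as $u_1v_1+\dots+u_4v_4$, with all $u_i,v_i\in A$, is at least
$$\frac{|A|^8}{r}-\frac{r-1}{r}\,r^2|A|^4.$$
This is positive because $|A|^4\ge r^3$.

*Step 3: composite moduli.* Let $Q$ be a product of $s$ primes, not necessarily distinct, each good or equal to $2$. We claim that $\mathcal S_{O_s(1)}$ meets every class modulo $Q$. We use induction on $s$, the case $s=0$ being trivial.

For each of the $s$ prime factors, choose $\beta\in\mathcal S_4$ congruent to $-1$ modulo that prime. Put $\mu=\prod(1+\beta)-1$. Then $\mu\equiv-1\pmod Q$, and expanding the product shows that $\mu\in\mathcal S_{O_s(1)}$.

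Fix a prime $r\mid Q$. For $i\in\mathbb Z/r$, choose $b_i\in\mathcal S_4$ with $b_i\equiv i\pmod r$. The integers
$$\theta_i=(b_i+1-b_{i+1})/r$$
have sum $1$. So each prime factor of $Q$ fails to divide some $\theta_i$. Hence there is a set $\mathcal I$ of at most $s$ indices such that the $\theta_i$ with $i\in\mathcal I$ generate the unit ideal modulo $Q/r$.

Given an integer $\rho$, choose $b_j\equiv\rho\pmod r$ and solve
$$(\rho-b_j)/r\equiv\sum_{i\in\mathcal I}\theta_iy_i\pmod{Q/r}.$$
By induction, we may take $y_i\in\mathcal S_{O_s(1)}$. Then
$$\rho\equiv b_j+\sum_{i\in\mathcal I}(b_i+1+\mu b_{i+1})\,y_i\pmod Q.$$
The right side lies in $\mathcal S_{O_s(1)}$, which proves the claim.

Apply the claim to $Q=((p+1)q)^e$, for which $s=O_e(1)$. To get a positive representative of $\rho$, represent $\rho-1$ and add $1$. ∎

## 5. Decomposing a complete bipartite graph

We identify a bipartite graph with its $0/1$ biadjacency matrix, up to permutations of the rows and of the columns.

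Fix $\Delta\ge1$. For $L\ge\Delta$, let $U$ be the cyclic shift matrix of order $L$, and put
$$Z(k,L)=I_k\otimes(I+U+\dots+U^{\Delta-1}).$$
This graph is isomorphic to its transpose.

**Proposition 6.** *Let $m,b,r,h$ be positive integers with $m=b+2\Delta$, $r\mid m$, $h\mid b$ and $b\ge6\Delta rh$. Then the complete bipartite graph $J_{2m+2b}$ is an edge-disjoint union of eight copies of $\Gamma^-$ and four copies of $\Gamma^+$, where*
$$\Gamma^-=J_m-Z(r,m/r),\qquad \Gamma^+=\begin{pmatrix}Z(h,b/h)&J_b\\J_b&Z(h,b/h)\end{pmatrix}.$$

*Proof.* Let $V$ be a set of $m$ points. For a permutation $\pi$ of $V$ whose cycles all have length at least $\Delta$, let $\mathcal W(\pi)$ be the multiset of its $m$ *windows*
$$\{v,\pi v,\dots,\pi^{\Delta-1}v\}\qquad(v\in V).$$
On $k$ cycles of length $L$, the incidence graph of points and windows is $Z(k,L)$.

*Step 1.* We construct permutations $\sigma_1,\sigma_2,\tau_1,\tau_2$ of $V$ such that:

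- each $\sigma_i$ has $r$ cycles of length $m/r$;
- each $\tau_i$ has $h$ cycles of length $b/h$ and one further cycle $E_i$ of length $2\Delta$;
- $\mathcal W(\sigma_1)\sqcup\mathcal W(\sigma_2)=\mathcal W(\tau_1)\sqcup\mathcal W(\tau_2)$.

Choose integers $\lambda_{ij}\ge6\Delta$, for $i\in\mathbb Z/r$ and $j\in\mathbb Z/h$, with all row sums $m/r$ and all column sums $b/h$, except that column $0$ has sum $b/h+2\Delta$. Such integers exist: after subtracting $6\Delta$ from every entry, the prescribed row and column sums are nonnegative and have equal totals.

Divide $V$ into ordered strings $P_{ij}$ of length $\lambda_{ij}-\Delta$ and $T_{ij}$ of length $\Delta$. We define permutations by saying which string follows which, using the rules
$$\varphi_1:P_{ij}\to T_{ij},\qquad \varphi_2:P_{ij}\to T_{i-1,j-1},$$
$$\psi_1:T_{ij}\to P_{i,j+1},\qquad \psi_2:T_{ij}\to P_{i+1,j}.$$
Further split $P_{00}$ into five strings $F,X,Y,Z,F'$, where $X,Y,Z$ have length $\Delta$ and $F,F'$ have length at least $\Delta$. The four permutations are as follows.

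| | rules | $P_{00}$ is replaced by | further cycle |
|---|---|---|---|
| $\sigma_1$ | $\varphi_1,\psi_1$ | $FXYZF'$ | none |
| $\sigma_2$ | $\varphi_2,\psi_2$ | $FZYXF'$ | none |
| $\tau_1$ | $\varphi_1,\psi_2$ | $FZF'$ | $XY$ |
| $\tau_2$ | $\varphi_2,\psi_1$ | $FXF'$ | $YZ$ |

Under $\sigma_1$ and $\sigma_2$, the next $P$-string after $P_{ij}$ is $P_{i,j\pm1}$. Under $\tau_1$ and $\tau_2$, it is $P_{i\pm1,j}$. So the cycle lengths are as required.

Every string has length at least $\Delta$. Hence the windows that start in a string depend only on that string and its successor. The pair $\sigma_1,\sigma_2$ uses the same multiset of successions as the pair $\tau_1,\tau_2$: each of the four rules once, together with
$$FX,\ XY,\ YZ,\ ZF',\ FZ,\ ZY,\ YX,\ XF'.$$
So the two multisets of windows agree. Call this multiset $\mathcal W$.

*Step 2.* Splitting $\mathcal W$ according to $\sigma_1$ and $\sigma_2$ shows that the non-incidence graph between $V$ and $\mathcal W$ is an edge-disjoint union of two copies of $\Gamma^-$.

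Now split $\mathcal W$ according to $\tau_1$ and $\tau_2$. Let $U_j$ be the family of the $b$ windows of $\tau_j$ outside $E_j$. The other $2\Delta$ windows of $\tau_j$ lie in $E_j$. Label each $E_j$ separately by $\mathbb Z/2\Delta$, so that $\tau_j$ acts on it by adding $1$.

Let $V_1,V_2$ be copies of $V$, and write $E_j^i$ for the copy of $E_j$ in $V_i$. Index both the rows and the columns of $J_{2m+2b}$ by
$$V_1\sqcup V_2\sqcup U_1\sqcup U_2.$$
Take the following subgraphs, where $i,j\in\{1,2\}$.

1. For each $i$, use the rows $V_i$ and the columns $U_1\sqcup U_2\sqcup E_i^1\sqcup E_i^2$. Let the column labelled $y$ in $E_i^j$ stand for the window of $E_j$ with labels $y,\dots,y+\Delta-1$. This identifies the columns with $\mathcal W$. Take the non-incidence graph.

2. For each $j$, use the columns $V_j$ and the rows $U_1\sqcup U_2\sqcup E_j^1\sqcup E_j^2$. Let the row labelled $x$ in $E_j^i$ stand for the window of $E_i$ with labels $x+1,\dots,x+\Delta$. Again take the non-incidence graph.

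3. For each $(i,j)$, use the rows $(V_i\setminus E_j^i)\sqcup U_i$ and the columns $U_j\sqcup(V_j\setminus E_i^j)$. Take all point–point pairs, all window–window pairs, and all incident pairs of a point and a window.

Types 1 and 2 together give eight copies of $\Gamma^-$. Type 3 gives four copies of $\Gamma^+$. We check that every pair is covered exactly once.

- The block $U_i\times U_j$ is covered by type 3.
- In $V_i\times U_j$, type 1 covers the non-incident pairs. Type 3 covers the incident pairs, since the windows in $U_j$ avoid $E_j$. The block $U_i\times V_j$ is covered in the same way by types 2 and 3.
- Consider a pair in $V_i\times V_j$. Call its row *special* if it lies in $E_j^i$, and its column *special* if it lies in $E_i^j$. If neither is special, only type 3 covers the pair. If only the column is special, only type 1 does. If only the row is special, only type 2 does.
- Suppose that both are special, with labels $x$ and $y$. Type 1 omits the pair exactly when $x-y\in\{0,\dots,\Delta-1\}$. Type 2 omits it exactly when $x-y\in\{-\Delta,\dots,-1\}$. These two sets partition $\mathbb Z/2\Delta$, so the pair is covered once. ∎

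## 6. Proof of the Theorem

Put $\kappa=K+2$, with $K$ as in Proposition 4. Let $n$ be a sufficiently large multiple of $4^\kappa D$. We construct a Hadamard matrix of order $2^{c+7}n$, where $c$ is an absolute constant.

### Parameters

Choose $\ell$ with $2^{(\ell-1)^3}\le n<2^{\ell^3}$. Take $p,q$ from Proposition 5, and put
$$a=p+1,\qquad a'=4q^4,\qquad g=a^\kappa,\qquad h=(a')^\kappa.$$
By (A) and (B), $a$ and $a'$ are Hadamard orders. Both are admissible values of $d$ in Proposition 4. Also $\gcd(g^2,h)=4^\kappa$, and $Dg^2h$ divides $(aq)^e$ for an absolute constant $e$.

By Proposition 5, we can choose positive integers $\varepsilon$ and then $\gamma$ with
$$\varepsilon\equiv-n\pmod{Dg^2},\qquad \varepsilon\equiv n\pmod{Dh},$$
$$(g-1)(\gamma+2\varepsilon)\equiv n\pmod{Dg^2},$$
such that each is at most $2^{O(\ell^2)}$ and is a sum of $O(1)$ elements of $R(128)$. The first two congruences are compatible because $4^\kappa D\mid n$. The third is solvable because $g$ is even, so that $g-1$ is coprime to $Dg^2$.

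Put $\delta=\gamma+2\varepsilon$. The third congruence shows that $D\mid\delta$. Define
$$w=\frac{2(n+\varepsilon)}{g^2},\qquad w_1=\frac{n-(g-1)\delta}{g^2},\qquad w_2=w-\delta-w_1,\qquad w_3=\frac{n-\varepsilon}{h}.$$
All four numbers are multiples of $D$. Since $g,h,\varepsilon,\delta$ are $n^{o(1)}$, we have $w_1\sim w_2\sim n/g^2$ and $w_3\sim n/h$. In particular, $0<w_i<2^{\ell^3}$ and $\varepsilon<w_3$.

Proposition 4, Lemma 2 and (R1) now give three facts.

- **(F1)** Bands of length $\varepsilon$, $\gamma$ or $\delta$ are boundedly signable.
- **(F2)** A band of length $w_1$ or $w_2$ is a sum of at most $K$ bands that are $2a$-signable.
- **(F3)** A band of length $w_3$ is a sum of at most $K$ bands that are $2a'$-signable.

We will apply Proposition 6 with this $h$ and with
$$\Delta=4\varepsilon,\qquad r=g^2,\qquad m=4(n+\varepsilon)=2wr,\qquad b=4(n-\varepsilon)=4w_3h.$$
Its hypotheses hold for large $n$.

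### The graph $\Gamma^-$

Let $C$ be Paley's matrix of order $a$. For $1\le i\le\kappa$, let $C_i$ be the Kronecker product of $\kappa$ matrices of order $a$, with $C$ in position $i$ and the identity elsewhere. The $C_i$ generate a commutative algebra $\mathcal C$ of matrices of order $g$.

In this subsection write $I=I_g$ and $J=J_g$. The weighing matrix $\prod_i(I+C_i)\in\mathcal C$ has pattern $J$. The $\kappa$ weighing matrices $C_i\prod_{j>i}(I+C_j)\in\mathcal C$ have symmetric patterns with sum $J-I$. So, by (F1), (S3) and (R1),
$$(J-I)\,S(0,\delta)\ \text{ is boundedly signable in }\mathcal C.\tag{3}$$

Define two symmetric patterns of order $g^2$:
$$G_1=I\otimes(J-I)\,S(0,\delta)+J\otimes J\,S(\delta,\delta+w_1),$$
$$G_2=\big[(J-I)\,S(0,\delta)+J\,S(\delta+w_1,w)\big]\otimes J+I\otimes I\,S(2\varepsilon,\delta).$$

*$G_1$ is boundedly signable.* Its first term is boundedly signable in $I\otimes\mathcal C$, by (3). Its second term is boundedly signable in $\operatorname{Mat}_g(\mathcal C)$, by (F2), (S3) and (R2) with $k=K+1$. These two algebras commute, so (R1) applies.

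*$G_2$ is boundedly signable.* By (3), (S1), (F2) and (S3), the bracket is a sum of at most $K+1$ disjoint symmetric patterns, each $2^{O(1)}a$-signable in $\mathcal C$. By (R2), after exchanging the two tensor factors, the first term of $G_2$ is boundedly signable. By (F1), the last term is boundedly signable in the algebra of scalar matrices. So (R1) applies again.

Since $I\otimes(J-I)+(J-I)\otimes J=J_r-I_r$, we have
$$G_1+G_2=J_r\,S(0,w)-I_r\,S(0,2\varepsilon).$$
At $z=1$, the row and column sums of $G_1$ are $2(g-1)\delta+2g^2w_1=2n$. Those of $G_1+G_2$ are $2g^2w-4\varepsilon=4n$. Hence those of $G_2$ are also $2n$.

Multiply $G_1$, $G_2$ and the frames that sign them by $z^{1/2}$. Then substitute the cyclic shift matrix of order $2w$ for $z$. All exponents lie in $\{-w+1,\dots,w\}$, so they remain distinct modulo $2w$. Thus the frames become weighing matrices, and $G_1+G_2$ becomes a copy of $J_m-Z(r,2w)=\Gamma^-$.

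Therefore $\Gamma^-$ is an edge-disjoint union of two $2n$-regular, boundedly signable graphs.

### The graph $\Gamma^+$

Put $X=J_2-I_2$ and define
$$G_3=I_{2h}\,S(0,\varepsilon)+X\otimes J_h\,S(0,w_3),$$
$$G_4=I_{2h}\,S(\varepsilon,2\varepsilon)+X\otimes J_h\,S(w_3,2w_3).$$
By (F1), the first term of each is boundedly signable in the scalar matrices. For the second term, apply (F3) and (R2) with $a'$, $k=K+1$ and the algebra $\Lambda$, and then tensor each block with $X$. By (R1), $G_3$ and $G_4$ are boundedly signable.

At $z=1$, their row and column sums are $2\varepsilon+2hw_3=2n$. Multiply by $z^{1/2}$ and substitute the cyclic shift matrix of order $4w_3$ for $z$. As before, distinct exponents remain distinct, and $G_3+G_4$ becomes a copy of $\Gamma^+$.

Therefore $\Gamma^+$ is also an edge-disjoint union of two $2n$-regular, boundedly signable graphs.

### The Hadamard matrix

We have $2m+2b=16n$. By Proposition 6, $J_{16n}$ is an edge-disjoint union of 24 graphs, each $2n$-regular on its own vertex set. By the two constructions above and (S1), there is one absolute constant $c$ such that, for each of these graphs $G$, the matrix $J_{2^c}\otimes G$ is the support of a weighing matrix.

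Put $N=2^{c+1}n$, and replace every vertex by $2^c$ copies. This partitions $J_{8N}$ into the supports of 24 weighing matrices of norm $N$. Counting degrees shows that every row, and every column, belongs to exactly eight of them.

Let $W$ be the direct sum of these weighing matrices. It has order $64N$, and $WW^T=NI$. Group together the eight rows of $W$ that come from the same row of $J_{8N}$, and group the columns in the same way. Because the supports partition $J_{8N}$, every $8\times8$ block of $W$ contains exactly one nonzero entry, which is $\pm1$. Hence
$$H=(I_{8N}\otimes H_8)\,W\,(I_{8N}\otimes H_8)$$
has all entries $\pm1$, and $HH^T=64N\,I$. So $H$ is a Hadamard matrix of order $64N=2^{c+7}n$.

Taking $n=4^\kappa Dv$ gives one exponent $t$ such that $2^tv$ is a Hadamard order for all sufficiently large $v$. Seberry's theorem [16] supplies an exponent for each of the finitely many remaining $v$. Let $t_0$ be the largest of these exponents. Tensoring with copies of $H_2$ gives every order $2^tv$ with $t\ge t_0$. ∎
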